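\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{definition}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}

\title{A sharp $(n-1)$-linear Kakeya estimate under the polynomial Wolff axioms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Guth and Zahl conjectured that $\delta$-tubes in $\RR^n$ which do not cluster in semialgebraic sets are essentially disjoint. In $\RR^4$ they proved a trilinear estimate at dimension $13/4$. That estimate is the source of the exponent in Rai Choudhuri's theorem on sticky Kakeya sets.

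We prove the conjectured volume bound, for every $n\geq 3$, for densely shaded tubes such that a typical point lies in $n-1$ tubes with independent directions. In $\RR^4$ this raises the trilinear exponent from $13/4$ to the sharp value $4$. The tubes need not be sticky or direction-separated. The bound follows from a structure theorem: every such arrangement concentrates near a hypersurface of bounded degree, with essentially the density predicted by its multiplicity.
\end{abstract}

\section{Introduction}

The Kakeya conjecture asserts that a set in $\RR^n$ containing a unit segment in every direction has dimension $n$. Wolff \cite{wolff} observed that his bound $(n+2)/2$ uses the directions only to prevent tubes from clustering near planes. This suggests a stronger question: is clustering in simple sets the only way for many tubes to overlap? In $\RR^3$, Wang and Zahl \cite{wz1,wz2} showed that it is, with convex sets as the simple sets; see also \cite{gwz}. In $\RR^4$ convex sets are not enough, because of the lines on a quadric. Guth and Zahl \cite{gz} proposed the following replacement.

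A $\delta$-\emph{tube} is the $2n\delta$-neighborhood of a unit segment in $B(0,1)$. A set $\TT$ of $\delta$-tubes obeys the \emph{polynomial Wolff axioms}, with complexity $E$ and constant $K$, if
\[
\#\{T\in\TT:|T\cap S|\geq\lambda|T|\}\leq K|S|\delta^{1-n}\lambda^{-n}
\]
for all $\lambda\in[\delta,1]$ and all semialgebraic sets $S$ of complexity at most $E$. Conjecture 1.1 of \cite{gz} predicts that such tubes obey the Kakeya estimate, for some $E=E(n)$. Direction-separated tubes obey the axioms up to a factor $\delta^{-\epsilon}$ \cite{kr}, but they are a very special case.

A \emph{shading} assigns to each $T$ a union $Y(T)\subset T$ of grid $\delta$-cubes. We write $\TT_Y(Q)$ for the tubes whose shading contains the cube $Q$, and $v(T)$ for the direction of $T$. The average multiplicity is $\mu_Y=\sum|Y(T)|/|\bigcup Y(T)|$.

\begin{defi}
The pair $(\TT,Y)$ is $\eta$-\emph{transverse} if $\#\TT\leq\delta^{-100n}$, $\sum|Y(T)|\geq\delta^\eta\sum|T|$, and for every cube $Q$,
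\[
\#\{(T_1,\dots,T_{n-1})\in\TT_Y(Q)^{n-1}:|v(T_1)\wedge\dots\wedge v(T_{n-1})|\geq\delta^\eta\}\geq\delta^\eta(\#\TT_Y(Q))^{n-1}.
\]
\end{defi}

\begin{theo}\label{main}
For $n\geq3$ there is $E=E(n)$ with the following property. For every $\epsilon>0$ there are $\eta,\delta_0>0$ such that, if $\delta\leq\delta_0$, $(\TT,Y)$ is $\eta$-transverse, and $\TT$ obeys the polynomial Wolff axioms with complexity $E$ and constant $K$, then
\[
\Big|\bigcup_{T\in\TT}Y(T)\Big|\geq\delta^\epsilon K^{-1}\sum_{T\in\TT}|Y(T)|.
\]
\end{theo}

This is immediate from the next theorem, which assumes no axioms.

\begin{theo}\label{struct}
For $n\geq3$ there is $E=E(n)$ with the following property. For every $\epsilon>0$ there are $\eta,\delta_0>0$ such that the following holds if $\delta\leq\delta_0$ and $(\TT,Y)$ is $\eta$-transverse. There are $\rho\in[\delta,1]$ and a semialgebraic set $S$ of complexity at most $E$, with $|S|=O(\rho)$, such that
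\[
\#\{T\in\TT:|T\cap S|\geq|T|/2\}\geq\delta^\epsilon\mu_Y\,\rho\,\delta^{1-n}.
\]
The set $S$ lies within $O(\rho)$ of the complex zero set of a nonzero polynomial of degree at most $E$.
\end{theo}

Theorem \ref{struct} has content even at multiplicity $n-1$, since it always produces at least $\delta^{2-n+\epsilon}$ tubes. It is a tube analogue of the principle that lines with many intersections lie in doubly ruled surfaces \cite{gk}.

We now compare this with earlier work. The $n$-linear case is the theorem of Bennett, Carbery and Tao \cite{bct}, which needs no axioms. For the trilinear case in $\RR^4$, Guth and Zahl \cite{gz} obtained the volume $\delta^{3/4}$ for $\delta^{-3}$ tubes, that is, dimension $13/4$. Katz and Zahl \cite{kz} combined this with the planebrush, which gives $10/3$ for plany tubes. Rai Choudhuri \cite{rc1} showed that sticky sets attain the smaller of these two exponents. He later improved the trilinear bound slightly, using the three-dimensional theorem \cite{rc2}. For $n=3$, the volume bound in Theorem \ref{main} follows from \cite{wz2}.

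Recent manuscripts of OpenAI prove the Kakeya conjecture in $\RR^4$ \cite{oai} and, as reported in \cite{kul}, in all dimensions. Those statements concern a line in every direction. They do not apply to families with many parallel tubes, and we do not use them.

We do not prove the whole Guth--Zahl conjecture. Sparse shadings are not treated, and neither are arrangements that fail to be transverse. In $\RR^4$, by \cite[Proposition 4.1]{rc1}, what remains of the volume bound for dense shadings is the ``weakly plany'' case of that paper.

\subsection{A sketch of the proof}

Write a typical point as $(a,\psi)\in\RR^{n-1}\times\RR$, with the $n-1$ directions through it transverse to the vertical. Suppose the vertical fibers of the union are sparse at scale $\delta^p$. We look for a \emph{sheet}: a graph of thickness $\delta^p$ over a ball of radius $\delta^q$ that contains the tubes through its points. Let $q_0(p)$ be the infimum of the admissible $q$. We want to show $q_0(p)=0$.

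In Section \ref{sheets} we show that sheets are unique, because two different sheets through a typical point would fill the vertical fibers. We also show that sheets are algebraic of bounded degree. This adapts the vanishing-order argument used by Nadel for Fano varieties \cite{nadel}. Together these facts give $q_0'(p)>0$ whenever $q_0(p)>0$.

At a typical scale we may then freeze the directions. The tubes now act on the vertical fibers by translations. The total translation around a rectangle is a dot product, and it nearly preserves a sparse set. In Section \ref{parallel} we use the dot product theorem of Wang and Zahl to deduce that the translations depend polynomially on position. Applying that theorem to the twisting of grains is their idea \cite{wz1}.

It follows that a sheet can be enlarged at negligible cost in thickness. In Section \ref{final} we conclude that $q_0'(p)=\infty$, which a monotone function allows only on a null set.

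\section{Framework}\label{frame}

Put $k=n-1$. Suppose that Theorem \ref{struct} fails for some $\epsilon_0$. In a sufficiently saturated elementary extension of the standard universe there is then a counterexample with $\delta$ and $\eta$ infinitesimal. We fix it, together with a well-ordering, so that choices can be made definably.

Exponents such as $p,q,s,\xi,\epsilon$ are standard real numbers, and degrees are standard integers. We write $A\la B$ if $A\leq\delta^{-\epsilon}B$ for every standard $\epsilon>0$. The letter $C$ denotes standard constants that may change from line to line.

We replace repeated pigeonholing by coarse dimension \cite[\S2]{hr}. For tuples $z$ and $c$, let
\[
\dd(z/c)=\inf_X\ \operatorname{st}\frac{\log\#X}{\log(1/\delta)},
\]
where $X$ ranges over the sets containing $z$ that are definable from $c$ and the counterexample. Every tuple below lies in a definable set of size $\delta^{-O(1)}$. In particular, polynomials have coefficients on a sufficiently fine grid, and an algebraic function is coded by a polynomial and a choice of root. We use three standard facts.

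\begin{enumerate}[(D1)]
\item $\dd(z,z'/c)=\dd(z/z',c)+\dd(z'/c)$.
\item Given $z,c,c'$, there is $z'$ with the same definable properties as $z$ over $c$ and with $\dd(z'/c,c')=\dd(z/c)$. We call $z'$ a \emph{copy of $z$ over $c$, independent of $c'$}. By (D1), independence is symmetric.
\item Every definable set contains an element whose dimension is the exponent of its size. Conversely, finitely many upper bounds on conditional dimensions of a tuple hold, up to any standard error, as bounds on all the corresponding fibers of one definable set containing it.
\end{enumerate}

We say that $z$ is \emph{determined} by $c$ if $\dd(z/c)=0$. We write $z_r$ for $z$ rounded to the grid of spacing $\delta^r$.

\begin{lem}\label{point}
After permuting coordinates, there are a point $x=(a,\psi)\in(\delta\ZZ)^k\times\delta\ZZ$ and axes $\ell_1,\dots,\ell_k$ of tubes of $\TT$, passing within $O(\delta)$ of $x$, such that:
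\begin{enumerate}[(i)]
\item the horizontal parts of the unit directions of the $\ell_i$ have determinant $\ga1$ in absolute value;
\item $\dd(x/\ell_i)=1$ and $\dd(\ell_i/x)=m$ for every $i$, where $\delta^{-m}\ga\mu_Y$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a dyadic $\mu\geq\mu_Y/4$ such that the set $X$ of cubes of multiplicity about $\mu$ carries a fraction $\ga1$ of the incidences. Then $\mu\#X\ga\#\TT/\delta$. There are $\ga\mu^k\#X$ tuples consisting of a cube of $X$ and $k$ transverse tubes through it. Choose one of maximal dimension, and let $x$ be the corner of its cube.

By (D1), $\dd(x)$ and $\dd(\ell_i/x)$ are the exponents of $\#X$ and $\mu$. Hence $\dd(x,\ell_i)\geq\dd(\ell_i)+1$, which gives (ii). For (i), take as vertical the largest coordinate of the normal to the $k$ directions.
\end{proof}

In particular the $\ell_i$ have slopes $\la1$, and $\dd(a/\ell_i,a_q)=1-q$. Define the \emph{defect} of a parameter $c$ by
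\[
\df_{q,q'}(c)=k(q'-q)-\dd(a_{q'}/c,a_q),\qquad \df_q(c)=\df_{q,1}(c).
\]
It is nonnegative, and it does not increase when $[q,q']$ shrinks. Let $\BB_q$ be the complex ball of radius $10k\delta^q$ about $a_q$. A function ``on $\BB_q$'' is holomorphic on the double of this ball. Bounded changes of radii will be harmless.

Finally, put
\[
g(p)=\dd(\psi_p/a).
\]
This function is nondecreasing and $1$-Lipschitz. We call $p\in(0,1)$ a \emph{sparse scale} if $g'(p)$ exists and is less than $1$.

\section{Previous estimates}

We quote four results and translate the first three into the language of Section \ref{frame}.

\subsection{Multilinear Kakeya}

\begin{theo}[\cite{bct}]\label{bct}
If $\TT_i$ is a set of $\delta$-tubes in $\RR^k$ with directions close to the $i$th axis, $1\leq i\leq k$, then
$\int\prod_i(\sum_{T\in\TT_i}\chi_T)^{1/(k-1)}\leq C_\epsilon\delta^{k-\epsilon}\prod_i(\#\TT_i)^{1/(k-1)}$.
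\end{theo}

\begin{lem}\label{mk}
If $c$ is determined by $(\ell_i,a_q)$ for each $i$, then $\df_q(c)=0$.
\end{lem}

\begin{proof}
Let $c'$ consist of $c$, $a_q$, and the horizontal directions rounded to a precision $\ga1$ that is much finer than their determinant. The rounded directions have dimension zero, so $\dd(a/\ell_i,c')=1-q$. Put $Z=\dd(a/c')$ and $N_i=\dd(\ell_i/c')$. Then $\dd(\ell_i/a,c')=N_i+1-q-Z$. Apply Theorem \ref{bct} to the horizontal projections, after rescaling. By (D3) this gives $(k-1)Z+\sum_i(N_i+1-q-Z)\leq\sum_iN_i$. Thus $Z\geq k(1-q)$.
\end{proof}

\subsection{The Remez inequality}

A holomorphic function $G$ is \emph{algebraic of degree at most $D$} if its graph lies in a hypersurface of degree at most $D$. Sums, products, restrictions to lines and real parts of such functions are again algebraic of bounded degree. Here the real part of $G$ is $(G(z)+\overline{G(\bar z)})/2$.

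\begin{theo}[\cite{br,ry}]\label{remez}
Let $G$ be algebraic of degree at most $D$ on the complex ball $B(z,2r)$, where $z\in\RR^k$. If $\omega\subset\RR^k\cap B(z,r)$ is measurable, then $\sup_{B(z,r)}|G|\leq C(r^k/|\omega|)^C\sup_\omega|G|$, with $C=C(k,D)$.
\end{theo}

\begin{lem}\label{generic}
Let $G$ be algebraic of degree at most $D$ on $\BB_q$, and definable from $c$.
\begin{enumerate}[(i)]
\item If $\df_q(c)\leq\xi<1-q$, then $\sup_{\BB_q}|G|\la\delta^{-C\xi}|G(a)|$.
\item If $G$ is a real polynomial whose oscillation on $\BB_q$ is both $\la1$ and $\ga1$, and $\df_{q,q+\sigma}(c)\leq\xi$, then $\dd(G(a)_\sigma/c,a_q)\geq\sigma-C\xi$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) A definable sublevel set of $|G|$ containing $a$ contains a fraction $\ga\delta^\xi$ of the grid points of $\BB_q$. It is semialgebraic of bounded complexity, so its relative measure is also $\ga\delta^\xi$. Apply Theorem \ref{remez}.

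(ii) We may assume that $\xi/\sigma$ is small. Rescale $\BB_q$ to the unit ball. As in (i), $|\nabla G(a)|\ga\delta^{C\xi}$. Where this holds, the inverse image of an interval of length $\delta^\sigma$ meets $\la\delta^{-(k-1)\sigma-C\xi}$ cubes of side $\delta^\sigma$. Apply (D1).
\end{proof}

\subsection{Restricted projections}

The next statement is a consequence of \cite[Theorem 2.1]{ggw}, in the case of rank one projections along the moment curve.

\begin{theo}\label{ggw}
Given $D$, $\alpha\in(0,1]$ and $\epsilon>0$, there is $\eta>0$ such that the following holds for small $\delta$. Let $\mathcal P$ be a $\delta$-separated set of polynomials of degree at most $D$, with coefficients in $[-1,1]$. Suppose that each ball of radius $r\geq\delta$ in coefficient space contains at most $\delta^{-\eta}r^\alpha\#\mathcal P$ of them. Then for all $t\in[0,1]$ outside a set of measure $\delta^{\eta}$, and all $\mathcal P'\subset\mathcal P$ with $\#\mathcal P'\geq\delta^\eta\#\mathcal P$, the set $\{P(t):P\in\mathcal P'\}$ has $\delta$-covering number at least $\delta^{\epsilon-\alpha}$.
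\end{theo}

In the next lemma, $o(\sigma)$ refers to any sequence of instances with $D$ and $\gamma>0$ fixed. It says that a polynomial with sparse values is determined by one of its values.

\begin{lem}\label{value}
Let $P$ be a real polynomial of degree at most $D$ in $j\leq k$ variables, with coefficients $\la1$. Let $t\in[0,1]^j$ lie on the grid of spacing $\delta^\tau$, where $\tau\geq\sigma$. Suppose that $\dd(t/P,c)\geq j\tau-o(\sigma)$ and
\[
\dd(P(t)_{r'}/P(t)_r,t,c)\leq(1-\gamma)(r'-r)+o(\sigma)\qquad(0\leq r\leq r'\leq\sigma).
\]
Then $\dd(P_r/P(t)_r,t,c)=o(\sigma)$ for $0\leq r\leq\sigma$.
\end{lem}

\begin{proof}
First we reduce to $j=1$. Choose a grid point $t'\in[0,1]$ of maximal dimension over everything. Write $t=t^0+(t',t'^{D+1},\dots,t'^{(D+1)^{j-1}})$, up to rounding. Then $t^0$ is independent of $P$ over $c$, and $t'$ has maximal dimension over $(t^0,P,c)$, both up to $o(\sigma)$. The restriction of $P$ to this curve through $t^0$ determines $P$ in a bi-Lipschitz way. So we may add $t^0$ to $c$ and use the variable $t'$.

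Put $u(r)=\dd(P_r/c)$ and $e(r)=\dd(P(t)_r/t,c)$. Rescale arguments and values by $\sigma$, and pass to Lipschitz limits along a subsequence. At a point $r$ where both limits are differentiable, $u$ is nearly linear on a short interval $[r,r+h]$. So, conditionally on $P_r$, the polynomial $P$ satisfies the non-concentration hypothesis of Theorem \ref{ggw} on this range of scales, with exponent $\min(u'(r),1)$. Hence $e'\geq\min(u',1)$ almost everywhere.

Since $e'\leq1-\gamma$, we get $u'\leq e'$, and so $u\leq e$. Finally, $\dd(P_r/P(t)_r,t,c)\leq u(r)-e(r)$.
\end{proof}

\subsection{The dot product theorem}

This is a weakened form of \cite[Theorem 5.2]{wz1}, which rests on the radial projection theorem of Orponen, Shmerkin and Wang \cite{osw}.

\begin{theo}\label{dot}
For every $\epsilon>0$ there is $\eta>0$ such that the following holds for small $\delta$. Let $F,G$ be $\delta$-separated subsets of a fixed ball in $\RR^2$, each having at most $\delta^{-\eta}r/\delta$ points in any ball of radius $r\geq\delta$. Let $H\subset F\times G\times G$ with $\#H\geq\delta^{\eta-3}$. Then one of the following holds.
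\begin{enumerate}[(A)]
\item The $\delta$-neighborhood of some line contains at least $\delta^{\epsilon-1}$ points of $F$.
\item There are $\rho\geq\delta$ and an interval $I$ with $|I|\geq\delta^{-\eta}\rho$ such that $I\cap\{f\cdot(g_1-g_2):(f,g_1,g_2)\in H\}$ has $\rho$-covering number at least $(|I|/\rho)^{1-\epsilon}$.
\end{enumerate}
\end{theo}

\section{Sheets and multi-scale structure}\label{sheets}

\begin{defi}
A function $F$ on $\BB_q$ is a \emph{witness} for $(q,p)$ if, for every $i$:
\begin{enumerate}[(i)]
\item $F$ is determined by $(\ell_i,a_q)$;
\item over the real points of $\BB_q$, the vertical distance from $\ell_i$ to the graph of $F$ is $\la\delta^p$.
\end{enumerate}
The pair $(q,p)$ is \emph{good} if it has a real polynomial witness. Put $q_0(p)=\inf\{q>0:(q,p)\text{ is good}\}$.
\end{defi}

A good pair stays good when $q$ increases or $p$ decreases. The constant $\psi_p$ is a witness when $q\geq p$. Thus $q_0$ is nondecreasing and $q_0(p)\leq p$.

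The number $\psi_q$ is also determined by each $(\ell_i,a_q)$. So Lemmas \ref{mk} and \ref{generic}(i) show that an algebraic witness has defect zero and satisfies $|F-\psi|\la\delta^{\min(q,p)}$ on $\BB_q$.

We shall deduce Theorem \ref{struct} from the following statement.

\begin{theo}\label{goal}
For almost every sparse scale $p$, we have $q_0(p)=0$.
\end{theo}

For the rest of this section $p$ is a fixed sparse scale, and constants may depend on it.

\subsection{Uniqueness}

\begin{defi}
Let $q\leq p$. A $(q,\xi)$-\emph{sheet} is an algebraic function $F$ on $\BB_q$ such that
\[
\df_q(F)\leq\xi,\qquad \sup_{\BB_q}|F-\psi|\la\delta^{q-\xi},\qquad |F(a)-\psi|\la\delta^{p-\xi}.
\]
It \emph{contains} $\ell$ \emph{with error} $\xi'$ if their vertical distance over the real points of $\BB_q$ is $\la\delta^{p-\xi'}$.
\end{defi}

For $r>q$, let $[F]_{r,h}$ be the Taylor polynomial of $F$ at $a_r$, of large standard degree, written in the variable $\delta^{-r}(\cdot-a_r)$, with coefficients rounded to multiples of $\delta^h$. It is within $\la\delta^h$ of $F$ on $\BB_r$. If $|F-F'|\la\delta^h$ on $\BB_r$, then Cauchy's estimates show that $[F]_{r,h}$ is determined by $(F',a_r)$.

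\begin{lem}\label{unique}
For every $D$ there is $C$ such that the following holds for all small $\xi>0$. Let $F$ be a $(q,\xi)$-sheet of degree at most $D$. Let $F'$ be algebraic of degree at most $D$ on $\BB_q$, and suppose that either
\begin{enumerate}[(a)]
\item $F'$ is a $(q,\xi)$-sheet, or
\item $F'$ is real, $|F'(a)-\psi|\la\delta^{p-\xi}$, and for some $\Lambda\leq1-q$ we have $|F-F'|\la\delta^{p-\Lambda}$ on $\BB_q$ and $\df_{q,q+\Lambda}(F')\leq\xi$.
\end{enumerate}
Then $|F-F'|\la\delta^{p-C\xi}$ on $\BB_q$.
\end{lem}

\begin{proof}
By Lemma \ref{generic}(i), the imaginary part of a sheet is $\la\delta^{p-C\xi}$. So we may assume that $F$ and $F'$ are real. Put $G=F-F'$, and let $h(r)$ be the exponent of $\sup_{\BB_r}|G|$.

If the lemma fails, there is a sequence of instances with $h(q)<p-\sigma$, where $\sigma\to0$ and $\xi=o(\sigma)$. By Cauchy's estimates and Theorem \ref{remez}, for $r\leq r'$,
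\[
\min(h(r)+r'-r,\ p-\xi)\leq h(r')\leq h(r)+C_0(r'-r),
\]
where $C_0\geq1$ depends only on $n$ and $D$. Put $\sigma'=\sigma/(10C_0)$. Choose $q<q_1<q_3$ with $h(q_1)=p-\sigma$ and $h(q_3)=p-\sigma'$, and put $q_2=q_1+\sigma'$. Then $q_3-q_2\geq\sigma'$. Also $q_3+\sigma'\leq q+p-h(q)$, which is at most $p+\xi$ in case (a) and at most $q+\Lambda$ in case (b). In both cases
\begin{equation}\label{topdef}
\df_{q_3,q_3+\sigma'}(F')\leq\xi .
\end{equation}

\emph{Step 1: nearby sheets of the first kind are parallel.} Put $F_0=[F]_{q_1,p-\sigma}$ and $c=(a_{q_2},F_0)$. On $\BB_{q_2}$ we have $F=F_0+\delta^{p-\sigma}P$ up to $\la\delta^p$. Here $P$ is a polynomial of degree $O(C_0)$ in the rescaled variable, with coefficients $\la1$. Since $\df_q(F)\leq\xi$ and $g'(p)<1$, Lemma \ref{value} applies to $P$ at the point $a$.

Put $F_1=F_0+\delta^{p-\sigma}P_{\sigma-\sigma'}$. The lemma gives $\dd(F_1/c,a,\psi_{p-\sigma'})=o(\sigma)$. Now let $c'=(c,a_{q_3},[F]_{q_3,p-\sigma'})$. The pair $(c',a)$ determines $\psi_{p-\sigma'}$. Both $c'$ and $F_1$ are determined by $(F,a_{q_3})$, so $a$ is independent of $F_1$ over $c'$ up to $\xi$. Hence $\dd(F_1/c')=o(\sigma)$. But $c'$ is also determined by $(F',a_{q_3})$. Therefore \eqref{topdef} gives
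\begin{equation}\label{joint}
\df_{q_3,q_3+\sigma'}(F',F_1)=o(\sigma).
\end{equation}

\emph{Step 2: the second sheet crosses them.} We have $|F-F_1|\la\delta^{p-\sigma'}$ on $\BB_{q_2}$. Since $q_3-q_2\geq\sigma'$, the function $F-F_1$ is constant up to $\la\delta^p$ on $\BB_{q_3}$. On that ball, therefore, $F'-F_1$ equals $-G$ plus a constant, up to $\la\delta^p$. So it is within $\la\delta^p$ of a polynomial of degree $O(C_0)$ whose oscillation has exponent $p-\sigma'$. We can choose this polynomial definably from $(F',F_1,a_{q_3})$.

Put $w=\psi-F_1(a)$. By \eqref{joint} and Lemma \ref{generic}(ii),
\[
\dd(w_{p-\xi}/F_1,a_{q_3})\geq\sigma'-o(\sigma).
\]
On the other hand, $w_{p-\xi}$ is determined by $(F,a_{q_3})$, so it is independent of $a$ over $(F_1,a_{q_3})$ up to $\xi$. Since $|w|\la\delta^{p-\sigma'}$, we obtain $g(p)-g(p-\sigma')\geq\sigma'-o(\sigma)$. This contradicts $g'(p)<1$.
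\end{proof}

The next lemma says that moving along a fresh line cannot lower dimension.

\begin{lem}\label{move}
Let $c$ determine $a_q$, and let $\ell_i$ be independent of $c$ over $x$. If $x'$ is a copy of $x$ over $(\ell_i,a_q)$, independent of $c$, then $\dd(x'/c)\geq\dd(x/c)$.
\end{lem}

\begin{proof}
$\dd(x'/c)+m\geq\dd(x',\ell_i/c)=\dd(\ell_i/c)+1-q\geq\dd(x,\ell_i/c)=\dd(x/c)+m$.
\end{proof}

We use it together with the inequality
\begin{equation}\label{split}
\dd(x/c)\leq\dd(a/c)+\dd(\psi_p/a,c)+\dd(\psi/a,\psi_p).
\end{equation}
Equality holds if $c$ is independent of $x$ over $(a,\psi_p)$.

The following lemma removes the defect of a sheet at a small cost in thickness. It prevents errors from accumulating over many scales.

\begin{lem}\label{reset}
Let $\xi>0$ be small. Suppose that for each $i$ there is a $(q,\xi)$-sheet of degree at most $D$ containing $\ell_i$ with error $\xi$. Then $(q+\epsilon,p-C\xi)$ is good for every $\epsilon>0$, where $C$ depends only on $n,p,D$.
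\end{lem}

\begin{proof}
Let $F$ be a copy of one of these sheets over $(a,\psi_p)$, independent of $(x,\ell_1,\dots,\ell_k)$. By Lemma \ref{unique}, $F$ contains every $\ell_i$ with error $C\xi$.

Fix $i$, and let $(x',F')$ be a copy of $(x,F)$ over $(\ell_i,a_q)$, independent of $(x,F)$. Then $F'$ also contains $\ell_i$ with error $C\xi$. Lemma \ref{move}, with the roles of $x$ and $x'$ exchanged, gives
\[
\dd(x/F',a_q)\geq\dd(x/F,a_q)\geq k(1-q)-\xi+\dd(\psi/a,\psi_p).
\]
By \eqref{split}, $F'$ is a $(q,C\xi)$-sheet at $x$. By Lemma \ref{unique}, $|F-F'|\la\delta^{p-C\xi}$.

Hence $F^*=\operatorname{Re}[F]_{q+\epsilon,p-C\xi}$ is determined by $(F',a_{q+\epsilon})$. It is also independent of $F'$ over $(\ell_i,a_{q+\epsilon})$, so it is determined by $(\ell_i,a_{q+\epsilon})$. As $F^*$ does not depend on $i$, it is the required witness.
\end{proof}

\subsection{Sheets have bounded degree}

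Put $e=nk^k$. For a nonzero polynomial $Q(a,\psi)$, choose a nonzero polynomial $\Delta_Q(a)$, of degree bounded in terms of $\deg Q$, off whose zero set the distinct roots of $Q(a,\cdot)$ are locally holomorphic. One can use the leading coefficient and discriminant of the squarefree part of $Q$.

\begin{lem}\label{root}
Let $Q$ of degree at most $e$ and $\psi^0\in\RR$ be definable from $c$, and let $\df_q(c)\leq\xi$ with $\xi$ small. Let $\zeta$ be a complex zero of $Q(a,\cdot)\not\equiv0$ with $|\zeta-\psi^0|\la\delta^{q-\xi}$. Put $q'=q+C\xi+\epsilon$, where $\epsilon>0$ is small. Then a branch $F$ of $Q=0$ with $F(a)=\zeta$ is holomorphic on $\BB_{q'}$ and determined by $(c,a_{q'})$, and $|F-\psi^0|\la\delta^{q-C\xi}$ there. If $|\Delta_Q(a)|\ga\sup_{\BB_q}|\Delta_Q|$, we may take $q'=q+\epsilon$.
\end{lem}

\begin{proof}
By Lemma \ref{generic}(i), $|\Delta_Q(a)|\ga\delta^{C\xi}\sup_{\BB_q}|\Delta_Q|$. So $\Delta_Q$ has no zeros on the double of $\BB_{q'}$, and there are at most $e$ branches there. Apply Lemma \ref{generic}(i) to $F-\psi^0$.
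\end{proof}

\begin{lem}\label{degree}
Let $(q,p')$ be good, with $q<p'<1$. There are a parameter $c$, determined by each $(\ell_i,a_q)$, and a polynomial $Q$ of degree at most $e$, definable from $c$, with the following property. For every small $\epsilon>0$, some branch of $Q=0$ is a witness for $(q+\epsilon,p')$, and $Q(a,\cdot)\not\equiv0$.
\end{lem}

\begin{proof}
Let $F$ be a polynomial witness. Rescale $\BB_q$ to unit size, and write points as $(z,F(z)+\delta^{p'}w)$. For a polynomial $Q$ of degree at most $e$, let $\|Q\|_{z,\rho}$ be the supremum of $|Q|$ over the points with horizontal part within $\rho$ of $z$ and with $|w|\leq1$. In these coordinates $Q$ is a polynomial of standard degree. So changing the radii or the range of $w$ by factors $\la1$ changes the norm by a factor $\la1$.

For a suitable dyadic $\lambda\la1$, the point $a$ lies in the following semialgebraic set $A$. We put $z\in A$ if $k$ lines pass through $(z,F(z))$ that have slopes at most $\lambda$, have horizontal determinant at least $1/\lambda$, and stay in $|w|\leq\lambda$ for unit length. Put $c=(F,x_q,\lambda)$. By Lemma \ref{mk}, $\df_q(c)=0$, so $|A|\ga1$.

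Choose the $k$ lines semialgebraically, and let $v_i(z)$ be their horizontal directions. A bounded semialgebraic map has gradient at most $\Lambda$ outside a semialgebraic set of measure $O(1/\Lambda)$, and a semialgebraic set of measure $\ga1$ contains a ball of radius $\ga1$; see \cite{yc}. So the $v_i$ are Lipschitz with constant $\la1$ on a ball of radius $\ga1$, with center $z_0$.

Let $\rho=\delta^\theta$ with $\theta>0$. Vertical translates of the chosen lines are again lines, and $Q$ has degree at most $e$ on each of them. For $t$ in an interval of length $\ga1$, the map $z\mapsto z+tv_i(z)$ is a small Lipschitz perturbation of a translation. Therefore
\[
\|Q\|_{z+tv_i(z),\rho}\la\rho^{-e}\|Q\|_{z,\rho}.
\]
Starting from $z_0$ and moving along $v_1,\dots,v_k$ in turn, we reach every point of a ball of radius $\ga1$. Hence
\begin{equation}\label{three}
\|Q\|_{z_0,1}\la\rho^{-ke}\|Q\|_{z_0,\rho}.
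\end{equation}

Since $\binom{ke+k}{k}<\binom{e+n}{n}$, we can choose $Q\neq0$ such that $Q(z,F(z))$ vanishes to order $ke+1$ at $z_0$. Write $Q=\sum_jQ_j(z)w^j$. The term $Q_0$ contributes $\la\rho^{ke+1}\|Q\|_{z_0,1}$ to $\|Q\|_{z_0,\rho}$. By \eqref{three}, some $Q_j$ with $j\geq1$ has supremum $\ga\rho^{ke}\|Q\|_{z_0,1}$.

As $\theta$ is arbitrary, Lemma \ref{generic}(i) gives $\max_{j\geq1}|Q_j(a)|\ga\|Q\|_{z_0,1}$. So $Q(a,\cdot)$ has a zero with $|w|\la1$. Lemma \ref{root} gives a branch through this zero on $\BB_{q+\epsilon}$. By Lemma \ref{generic}(i), the branch is within $\la\delta^{p'}$ of $F$ on that ball.
\end{proof}

Bounded degree allows us to continue a sheet along a line. For $z\in\RR^n$, put
\[
M(z)=\max_{|\beta|\geq0}\delta^{p|\beta|}|\partial^\beta Q(z)|,\qquad N(z)=\max_{j\geq1}\delta^{pj}|\partial_\psi^jQ(z)|.
\]
If $N(z)>0$ and $M(z)\leq\Lambda N(z)$ with $\Lambda\geq1$, then $Q$ has a complex zero at vertical distance $O(\Lambda\delta^p)$ from $z$.

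\begin{lem}\label{extend}
Let $\deg Q\leq e$ and $Q(a,\cdot)\not\equiv0$. Suppose that a branch $F$ of $Q=0$ is a $(q,\xi)$-sheet with $\df_q(F,Q)\leq\xi$, and that it contains $\ell_i$ with error $\xi$. Let $0\leq q'\leq q$. Then
\[
M(z)\la\delta^{-C(\xi+q-q')}N(x)
\]
for all $z$ within $O(\delta)$ of $\ell_i$ with $|z-x|\la\delta^{q'}$.
\end{lem}

\begin{proof}
Write $Q(z,F(z)+w)=\sum_{j\geq1}Q_j(z)w^j$. Since $|F(a)-\psi|\la\delta^{p-\xi}$, we have $\delta^{pj}|Q_j(a)|\la\delta^{-C\xi}N(x)$. By Lemma \ref{generic}(i), $|Q|\la\delta^{-C\xi}N(x)$ on the complex region $z\in\BB_q$, $|w|\la\delta^{p-\xi}$. This region contains a ball of radius $\ga\delta^p$ about each point of $\ell_i$ over $B(a,\delta^q)$. Cauchy's estimates give the case $q'=q$. The general case follows because each $\partial^\beta Q$ has degree at most $e$ on $\ell_i$.
\end{proof}

\subsection{A first extension estimate}

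\begin{prop}\label{crude}
If $q_0(p)>0$, there is $C$ such that $q_0(p-Cs)\leq q_0(p)-s/2$ for all small $s>0$.
\end{prop}

\begin{proof}
If $q_0(p)=p$, this follows from $q_0(p-s)\leq p-s$. Otherwise take $q$ with $q_0(p)<q<q_0(p)+s/4$, and take $c$ and $Q$ from Lemma \ref{degree} with $p'=p$. Replace them by a copy over $(a,\psi_p,x_q)$, independent of $x$. Then
\begin{equation}\label{start}
\dd(x/c)\geq k(1-q)+\dd(\psi/a,\psi_p).
\end{equation}

We construct copies $x^0=x,x^1,x^2,\dots$ of $x$. Given $x^j=(a^j,\psi^j)$, choose a copy $(\ell^j_1,\dots,\ell^j_k)$ of its $k$ lines, independent of $c$ over $x^j$. Choose an index $i$, to be specified below. Let $x^{j+1}$ be a copy of $x^j$ over $(\ell_i^j,a^j_{q-s})$, independent of $c$. All the $a^j$ have the same rounding $a_{q-s}$, and by Lemma \ref{move} every $x^j$ satisfies \eqref{start}.

We claim that $Q(a^j,\cdot)\not\equiv0$ has a zero within $\la\delta^{p-Cs}$ of $\psi^j$, where $C$ depends on $j$. Suppose this holds for $j$. By \eqref{split} and \eqref{start}, the defect of $c$ for $a^j$ at scale $q-s$ is at most $Cs$. Lemma \ref{root} then gives a branch of $Q=0$ that is a $(q+Cs,Cs)$-sheet at $x^j$.

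The point $x^j$ also has its own witness of degree at most $e$, by Lemma \ref{degree}. By Lemma \ref{unique} the two sheets agree up to $\delta^{p-Cs}$. So the branch contains every $\ell^j_i$ with error $Cs$. Lemma \ref{extend} gives $M(x^{j+1})\la\delta^{-Cs}N(x^j)$. Since $x^{j+1}$ has maximal dimension on its segment of $\ell_i^j$, we have $N(x^{j+1})\ga N(x^j)$; the displacement $O(\delta)$ from the axis is negligible because $p<1$. This proves the claim for $j+1$.

Now we specify $i$. Rescale $\BB_{q-s}$ to unit size, and normalize $\Delta_Q$ to have supremum $1$. Let $\nu$ be the least order of a derivative of $\Delta_Q$ that is $\ga1$ at $a^j$. If $\nu\geq1$, some derivative of order $\nu-1$ has gradient $\ga1$ there. By transversality it has directional derivative $\ga1$ along one of the lines $\ell_i^j$, and we move along that line. This derivative of order $\nu-1$ is then $\ga1$ at $a^{j+1}$.

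After at most $\deg\Delta_Q$ steps we have $|\Delta_Q(a^j)|\ga1$. Lemma \ref{root} now gives a $(q-s+\epsilon,Cs)$-sheet at $x^j$, for arbitrarily small $\epsilon$. It contains each $\ell^j_i$ with error $Cs$ on the smaller ball used above, and hence on the whole ball by Theorem \ref{remez}. Apply Lemma \ref{reset} at $x^j$. Since $x^j$ and its lines are a copy of $x$ and its lines, the proposition follows.
\end{proof}

\section{The parallel case}\label{parallel}

This section is finitary. Fix $k,D$ and $\gamma>0$, and let $R\to\infty$. The statements can equivalently be read as saying that each error $o(1)$ in the conclusions is small once those in the hypotheses are small enough.

Put $\Gamma=\{1/R,2/R,\dots,1\}$. A subset is \emph{dense} if it has proportion at least $R^{-o(1)}$. We write $f\simeq f'$ if $|f-f'|\leq R^{o(1)}$. A set $U\subset\ZZ$ is \emph{sparse} if, for every interval $I$ and $1\leq\rho\leq|I|$, the set $U\cap I$ has $\rho$-covering number at most $R^{o(1)}(|I|/\rho)^{1-\gamma}$. For $b\in\Gamma^k$, let $b_{-i}$ be $b$ with its $i$th coordinate deleted.

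\begin{prop}\label{model}
Let $G\subset\Gamma^k\times(\ZZ\cap[-R,R])$ and $N\geq1$, with $\#G\geq R^{k-o(1)}N$. Let
\[
p_i(b)=\sum_{j=1}^D\alpha_{ij}(b_{-i})\,b_i^j,\qquad|\alpha_{ij}|\leq R,
\]
where the $\alpha_{ij}$ are arbitrary functions. Suppose that for each $i$ and each value of $b_{-i}$, the set of integers $\lfloor w-p_i(b)\rfloor$ with $(b,w)\in G$ is sparse and has at most $R^{o(1)}N$ elements.

Then there are a polynomial $\Phi$ of degree $O_{k,D}(1)$ and $R^{k-o(1)}$ points $(b,w)\in G$, with distinct $b$, such that $w\simeq\Phi(b)$ and $t\mapsto(\Phi-p_k)(b_{-k},t)$ is constant on $[0,1]$ up to $R^{o(1)}$.
\end{prop}

We need two lemmas.

\begin{lem}\label{concat}
Let $X\subset\Gamma^j$ be dense, and let $f:X\to\RR$. Suppose that on the intersection of $X$ with each axis-parallel line, $f\simeq$ a polynomial of degree at most $D$. Then on a dense subset of $X$, $f\simeq$ one polynomial of degree at most $D$ in each variable.
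\end{lem}

\begin{proof}
By H\"older's inequality, $X$ contains a dense set of product grids with $D+2$ nodes in each coordinate. We may keep only those whose nodes are $R^{-o(1)}$-separated. Fix the first $D+1$ nodes in each coordinate so that a dense set of choices of the last nodes remains. Apply Lagrange interpolation in each variable in turn.
\end{proof}

\begin{lem}\label{holonomy}
Let $\mathcal S\subset\Gamma$, and let
\[
B(s,t)=\Big\lfloor\sum_{i=1}^D\alpha_i(s)t^i-\sum_{j=1}^D\beta_j(t)s^j\Big\rfloor,\qquad|\alpha_i|,|\beta_j|\leq R.
\]
Let $U_s,W_t\subset\ZZ$ be uniformly sparse sets with at most $N$ elements. Suppose that
\[
\sum_{s\in\mathcal S,\,t\in\Gamma}\#\{(u,u')\in U_s\times W_t:|u+B(s,t)-u'|\leq2\}\geq R^{2-o(1)}N.
\]
Then on a dense subset of $\mathcal S$, every $\alpha_i\simeq$ a polynomial of degree $O_D(1)$.
\end{lem}

\begin{proof}
We may assume that $D$ is even. Averages $\EE$ are over $\Gamma$ or its powers, and $\mathrm e(y)=\exp(2\pi iy)$.

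\emph{Step 1: a sparse set of periods.} Put $\omega(\lambda)=\EE_s|\widehat{1_{U_s}}(\lambda)|^2+\EE_t|\widehat{1_{W_t}}(\lambda)|^2$ for $\lambda\in\RR/\ZZ$. Its Fourier coefficients are
\[
\check\omega(y)=\EE_s\#(U_s\cap(U_s+y))+\EE_t\#(W_t\cap(W_t+y))\in[0,2N].
\]
Any set $\Pi=\{y:\check\omega(y)\geq R^{-o(1)}N\}$ is sparse. Indeed, let $\Pi'\subset\Pi\cap I$ be $\rho$-separated. For each $u$, at most $R^{o(1)}(|I|/\rho)^{1-\gamma}$ elements of $u+\Pi'$ lie in any one $U_s$ or $W_t$. Summing $\check\omega$ over $\Pi'$ gives the same bound for $\#\Pi'$.

\emph{Step 2: making the powers independent.} Let $K_\lambda(s,t)=1_{\mathcal S}(s)\mathrm e(\lambda B(s,t))$. By Plancherel and the hypothesis, $\int\omega\|K_\lambda\|_{\rm op}\geq R^{-o(1)}N$. The operator norm is at most the box norm $\|K_\lambda\|_\Box$, whose fourth power is the alternating average over rectangles.

For $S,T\in\Gamma^D$, put
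\[
\widetilde B(S,T)=\sum_{f,h=1}^D(-1)^{f+h}B(s_f,t_h),\qquad\Xi(S)=\int\omega(\lambda)\,\EE_T\,\mathrm e(\lambda\widetilde B(S,T))\,d\lambda.
\]
The inner average is nonnegative, since $D$ is even. Two applications of H\"older's inequality give $\EE_{S,T}1_{\mathcal S^D}\mathrm e(\lambda\widetilde B)\geq\|K_\lambda\|_\Box^{D^2}$. By Jensen's inequality, $\Xi(S)\geq R^{-o(1)}N$ on a dense set $\mathcal G\subset\mathcal S^D$.

Put $\sigma_j=\sum_f(-1)^fs_f^j$ and $A_i=\sum_f(-1)^f\alpha_i(s_f)$. Define $\tau_i$ and $A'_j$ from $T$ and $\beta_j$ in the same way. Then
\begin{equation}\label{bilinear}
\widetilde B\simeq\sum_i\tau_iA_i-\sum_j\sigma_jA'_j.
\end{equation}
The Jacobian of $S\mapsto\sigma$ is a multiple of a Vandermonde determinant. Discard the negligible set of $S$ whose coordinates are not $R^{-o(1)}$-separated. The rest splits into $R^{o(1)}$ classes, on each of which $\sigma$, rounded to the grid $R^{-1}\ZZ^D$, determines $S$. The same holds for $T$ and $\tau$.

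We restrict $\mathcal G$ to one class, and use the rounded $\sigma$ and $\tau$ as variables. Thus $A$ is a function of $\sigma$. Rounding preserves \eqref{bilinear}.

\emph{Step 3: the dot product theorem.} Let $\mathcal G'\subset\mathcal G$ be any dense subset, and fix indices $i,j$. For some class $\mathcal T$ of $T$, the kernel $\widetilde K_\lambda=1_{\mathcal G'}1_{\mathcal T}\,\mathrm e(\lambda\widetilde B)$ satisfies
\[
\int\omega\,|\EE_{\sigma,\tau}\widetilde K_\lambda|\geq R^{-o(1)}N.
\]
Divide the variables into blocks by fixing all coordinates other than $\sigma_j$ and $\tau_i$. On each block the average of $\widetilde K_\lambda$ is at most its box norm. Raise this to the fourth power and integrate against $\omega$. We find a dense set of blocks, each containing a dense set of rectangles on which the alternating sum of $\widetilde B$ lies in a set $\Pi$ as in Step 1.

In such an alternating sum, the terms of \eqref{bilinear} that depend only on $\sigma$ or only on $\tau$ cancel. What remains is
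\[
(\tau_i-\tau_i')(A_i(\sigma)-A_i(\sigma'))-(\sigma_j-\sigma'_j)(A'_j(\tau)-A'_j(\tau')).
\]
Fix a popular $\sigma'$. The displayed quantity is $R$ times the dot product of
\[
\big(\sigma_j-\sigma_j',\ (A_i(\sigma)-A_i(\sigma'))/R\big)
\]
with a difference of two points of the form $(-A'_j(\tau)/R,\ \tau_i)$. Both sets are graphs over a grid of spacing $1/R$. So Theorem \ref{dot} applies with $\delta=1/R$, for every fixed $\epsilon<\gamma/2$.

Alternative (B) is impossible, since $\Pi$ is sparse. By (A), with $\epsilon\to0$ slowly, $A_i\simeq$ an affine function of $\sigma_j$ on a dense subset of the points of $\mathcal G'$ in the block. So there is a dense subset of $\mathcal G'$ on which this holds along every line parallel to the $\sigma_j$-axis.

\emph{Step 4: conclusion.} Apply Step 3 to all pairs $(i,j)$ in succession, and then apply Lemma \ref{concat}. On a dense set of $S$, every $A_i\simeq$ a multi-affine polynomial in $\sigma(S)$. Fixing popular values of $s_2,\dots,s_D$ proves the lemma.
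\end{proof}

\begin{proof}[Proof of Proposition \ref{model}]
The hypotheses pass to dense subsets of $G$. Fix $i\neq j$, and slice $G$ by fixing the coordinates of $b$ other than $t=b_i$ and $s=b_j$. In each slice containing $R^{2-o(1)}N$ points, let $\mathcal S$ be the set of $s$ that carry $R^{1-o(1)}N$ points. Apply Lemma \ref{holonomy} with $B=\lfloor p_i-p_j\rfloor$. It gives a dense subset of $G$ on which the coefficients of $p_i$ are $\simeq$ polynomials in $b_j$, when the other coordinates are fixed.

Do this for all pairs $(i,j)$ and apply Lemma \ref{concat}. We obtain a dense $G'\subset G$ and polynomials $P_i(b)$ of bounded degree whose coefficients in $b_i$ are $\simeq$ those of $p_i$ at all points of $G'$.

An \emph{$i$-line} is a set of points of $G'$ with given values of $b_{-i}$ and $\lfloor w-p_i(b)\rfloor$. There are at most $R^{k-1+o(1)}N$ of them. Delete poor $i$-lines repeatedly. We are left with a nonempty set in which every nonempty $i$-line, for every $i$, has at least $R^{1-o(1)}$ points.

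Start from a point $(b^0,w^0)$ of this set, and move along a $1$-line, then a $2$-line, and so on. We reach $R^{k-o(1)}$ points $(b,w)$ with distinct $b$. All of them satisfy $w\simeq\Phi(b)$, where
\[
\Phi(b)=w^0+\sum_{i=1}^k\big[P_i(b_1,\dots,b_i,b^0_{i+1},\dots,b^0_k)-P_i(b_1,\dots,b_{i-1},b^0_i,\dots,b^0_k)\big].
\]
Finally, $\Phi-P_k$ does not depend on $b_k$.
\end{proof}

\section{Proof of Theorems \ref{goal} and \ref{struct}}\label{final}

\begin{proof}[Proof of Theorem \ref{goal}]
For $\kappa=2^{-j}$, let $V_\kappa$ be the tuple of the $k$ directions rounded to precision $\delta^\kappa$. Put
\[
\phi_\kappa(r)=\sum_i\big(r-\dd(a_r/\ell_i,V_\kappa)\big).
\]
This function is nondecreasing, and $\phi_\kappa(1)\leq C\kappa$. So for all $r$ outside a null set $Z$, every $\phi_\kappa$ is differentiable at $r$ and $\phi_\kappa'(r)\to0$ as $\kappa\to0$.

Suppose that the theorem fails. The monotone function $q_0$ has a finite derivative almost everywhere. By Proposition \ref{crude}, this derivative is positive at every sparse $p$ where it exists and $q_0(p)>0$. A set on which a function has positive derivative, and whose image is null, is itself null. So we can fix a sparse $p$ such that
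\[
q:=q_0(p)>0,\qquad 0<q_0'(p)<\infty,\qquad q\notin Z.
\]
Choose an integer $L\geq4$ such that $q_0(p-Lt)<q-t$ for all small $t>0$, and put $\theta=1/(L+1)$.

We take $\kappa$ small and then $s$ much smaller. Below, $o(s)$ denotes a quantity whose ratio to $s$ tends to zero under this order of limits. We shall show that
\begin{equation}\label{aim}
q_0(p-o(s))\leq q-\theta s+o(s),
\end{equation}
which contradicts $q_0'(p)<\infty$.

\emph{Step 1: coordinates.} Let $F_0$ be a real algebraic witness for $(q-2s,p-2Ls)$ of degree $O_n(1)$. It is the real part of a branch from Lemma \ref{degree}, or a constant if $q-2s\geq p-2Ls$. Let $F_1$ be a polynomial witness for $(q-\theta s,p-L\theta s)$. Put
\[
w=\delta^{-p}(\psi-F_0(a)),\qquad q^*=q+10Ls,\qquad V=V_\kappa .
\]
Along each $\ell_i$, the coordinate $w$ is holomorphic and $\la\delta^{-2Ls}$ at scale $\delta^{q-2s}$. This has two consequences.

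First, at scale $\delta^{q-s}$ it agrees up to $\la1$ with its Taylor polynomial $P_i$ of degree $2L$. Second, the integer $w_0$ nearest to $w$ is determined by each $(\ell_i,a_{q^*})$. By Lemma \ref{mk}, $a$ is therefore independent of $w_0$ over $(F_0,a_{q^*})$. So for $-2Ls\leq r\leq r'\leq0$,
\begin{equation}\label{sparsew}
\dd(w_{r'}/w_r,F_0,a_{q^*})\leq g(p+r')-g(p+r)\leq(1-\gamma)(r'-r)+o(s),
\end{equation}
where $\gamma=1-g'(p)>0$.

Let $b=(b_1,\dots,b_k)$ be the coordinates of $a_{q^*}$ in the basis of rounded horizontal directions, on the grid of spacing $\delta^{q^*}$. Since $s\ll\kappa$, the coordinates $b_{-i}$ are determined by $(\ell_i,V,a_{q-2s})$. We regard $P_i$ as a polynomial in $b_i$. Since $q\notin Z$,
\begin{equation}\label{time}
\dd(b_i/\ell_i,V,a_r)\geq q^*-r-o(s)\qquad(q-2s\leq r\leq q^*).
\end{equation}

\emph{Step 2: the lines act by translations.} Apply Lemma \ref{value} to $\delta^{2Ls}P_i$, on its interval of length $\delta^{q-s}$. We take $\sigma=2Ls$ and the parameter $(F_0,V,a_{q-s},b_{-i})$. The hypotheses are \eqref{sparsew} and \eqref{time}. Put $\rho=L\theta s$, and let $\bar P_i$ be $P_i$ with its coefficients rounded to multiples of $\delta^{-\rho}$. We obtain
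\[
\dd(\bar P_i/F_0,V,b,w_{-\rho})=o(s).
\]

By Lemmas \ref{mk} and \ref{generic}(i), $|F_1-F_0|\la\delta^{p-2Ls}$ on $\BB_{q-\theta s}$. So $F_1-F_0$ is constant up to $\la\delta^p$ on $\BB_{q^*}$. Thus $w_{-\rho}$ is determined by $(F_0,F_1,a_{q^*})$.

Put $c=(F_0,F_1,V,x_{q-\theta s},b_{q-\theta s})$. It is determined by each $(\ell_i,V,a_{q-\theta s})$. By \eqref{time}, $b_i$ is independent of $\ell_i$ over $(c,b_{-i})$, up to $o(s)$. Hence
\[
\dd(\bar P_i/c,b_{-i})=o(s).
\]
After adding parameters of dimension $o(s)$ to $c$, we may assume that $\bar P_i$ is a $c$-definable function of $b_{-i}$.

On an interval of length $\delta^{q-\theta s}$, the difference $P_i-\bar P_i$ varies by $\la\delta^{-\rho+s-\theta s}=1$. So the integer $u_i=\lfloor w_0-\bar P_i(b_i)\rfloor$ is determined by $(\ell_i,c)$.

\emph{Step 3: reduction to the parallel case.} Rescale the cube of side $\delta^{q-\theta s}$ containing $b$ to the unit cube, and put $R=\delta^{-(10L+\theta)s}$. Let $p_i$ be $\bar P_i$ without its constant term, and let $\nu=\dd(w_0/b,c)$. Summing \eqref{time} over $i$ gives
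\[
\dd(b,w_0/c)\geq k(10L+\theta)s+\nu-o(s).
\]
Also by \eqref{time}, $u_i$ is independent of $b_i$ over $(c,b_{-i})$, up to $o(s)$. Given $(b,c)$, it is a known translate of $w_0$. Hence $\dd(u_i/b_{-i},c)\leq\nu+o(s)$, and $u_i$ satisfies the bounds \eqref{sparsew} conditionally on $(b_{-i},c)$.

By (D3), the point $(b,w_0)$ lies in a $c$-definable set $G$ that satisfies the hypotheses of Proposition \ref{model}, with $N=\delta^{-\nu}$ and $D=2L$. We may arrange that $|w|\leq\delta^{-2Ls-o(s)}$ on $G$.

Apply that proposition repeatedly, removing the resulting points each time, until the remainder is too small to contain $(b,w_0)$. Each removed set has at least $R^{k-o(1)}$ points, so the index of the set containing $(b,w_0)$ has dimension at most $\nu+o(s)$. Let $\Phi$ be the corresponding polynomial. Since $b$ determines $w_0$ within that set,
\[
\dd(b/\Phi,c)\geq k(10L+\theta)s-o(s).
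\]
By Theorem \ref{remez}, $|\Phi|\leq\delta^{-2Ls-o(s)}$ on the unit cube.

Put $F'=F_0+\delta^p\Phi$, with $\Phi$ now regarded as a polynomial in the horizontal variable. This function is real and algebraic, of degree bounded in terms of $n$ and $L$, and $\df_{q-\theta s,q^*}(F')=o(s)$. By the last conclusion of Proposition \ref{model} and Step 2, it contains $\ell_k$ with error $o(s)$ over $\BB_{q-\theta s}$.

\emph{Step 4: returning to full resolution.} Let $F$ be a copy of $F'$ over $(F_0,a_{q^*},w_0,x_{q-\theta s})$, independent of $a$. These parameters are determined by each $(\ell_i,a_{q^*})$. By Lemma \ref{mk}, $\df_{q^*}(F)=0$, and so $\df_{q-\theta s}(F)=o(s)$.

We have $|F(a)-\psi|\la\delta^{p-o(s)}$. Lemma \ref{generic}(i), applied to $F-\psi_{q-\theta s}$, then shows that $F$ is a $(q-\theta s,o(s))$-sheet. Moreover $|F-F'|\la\delta^{p-3Ls}$. By Lemma \ref{unique}(b) with $\Lambda=3Ls$, the sheet $F$ contains $\ell_k$ with error $o(s)$.

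The same argument applies to each $\ell_i$. Lemma \ref{reset} now gives \eqref{aim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{struct}]
We show that the counterexample fixed in Section \ref{frame} satisfies the conclusion of the theorem. Let $p_0$ be the least number in $[0,1]$ such that $g(1)-g(p_0)=1-p_0$.

If $p_0=0$, then $\dd(x)=n$ by Lemma \ref{mk}. So $\dd(\ell_1)=\dd(x)+m-1=k+m$, and we can take $\rho=1$ and $S=B(0,2)$.

Otherwise let $\epsilon>0$ be small. The sparse scales in $(p_0-\epsilon,p_0)$ have positive measure. By Theorem \ref{goal}, one of them has $q_0(p)=0$, and
\[
\dd(\psi/a,\psi_p)=g(1)-g(p)\geq1-p-\epsilon.
\]
Take $q>0$ very small in terms of $p$ and $\epsilon$. By Lemma \ref{degree}, there is a polynomial $Q$ of degree at most $e$, with $\df_q(Q)=0$, having a branch that is a witness for $(q,p)$. Replace $Q$ and this branch by a copy over $(a,\psi_p)$, independent of $(x,\ell_1)$. By Lemma \ref{unique}, the new branch contains $\ell_1$ with arbitrarily small error. By Lemma \ref{extend}, $M\la\delta^{-Cq}N(x)$ on the whole tube $T_1$ with axis $\ell_1$.

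Each $\partial_\psi^jQ$ has degree at most $e$ along $\ell_1$, and $Cq<1-p$. Hence $N\ga N(x)$ on at least half of $T_1$. For a suitable $\Lambda=\delta^{-Cq}$, half of $T_1$ therefore lies in
\[
S=\Big\{z\in B(0,2):\ \sum_\beta\delta^{2p|\beta|}|\partial^\beta Q(z)|^2<\Lambda^2\sum_{j\geq1}\delta^{2pj}|\partial^j_\psi Q(z)|^2\Big\}.
\]
This set has complexity at most $E=2e+2$. Put $\rho=\Lambda\delta^p$. Every point of $S$ is within vertical distance $O(\rho)$ of one of at most $e$ complex zeros of $Q$, so $|S|=O(\rho)$.

The set of tubes with half their volume in $S$ is definable from $Q$ and contains $T_1$. The exponent of its size is therefore at least
\[
\dd(\ell_1/Q)\geq\dd(x/Q)+m-1\geq k(1-q)+(1-p-\epsilon)+m-1 .
\]
So there are $\ga\delta^{\epsilon+Cq}\mu_Y\,\rho\,\delta^{1-n}$ such tubes. For $\epsilon$ and $q$ small in terms of $\epsilon_0$, this contradicts the choice of the counterexample.
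\end{proof}

\begin{thebibliography}{99}
\bibitem{bct} J. Bennett, A. Carbery and T. Tao, On the multilinear restriction and Kakeya conjectures, Acta Math. 196 (2006).
\bibitem{br} A. Brudnyi, On local behavior of analytic functions, J. Funct. Anal. 169 (1999).
\bibitem{ggw} S. Gan, S. Guo and H. Wang, A restricted projection problem for fractal sets in $\RR^n$, Camb. J. Math. 12 (2024).
\bibitem{gk} L. Guth and N. H. Katz, On the Erd\H{o}s distinct distances problem in the plane, Ann. of Math. 181 (2015).
\bibitem{gwz} L. Guth, H. Wang and J. Zahl, A streamlined proof of the Kakeya set conjecture in $\RR^3$, arXiv:2601.14411.
\bibitem{gz} L. Guth and J. Zahl, Polynomial Wolff axioms and Kakeya-type estimates in $\RR^4$, Proc. Lond. Math. Soc. 117 (2018).
\bibitem{hr} E. Hrushovski, On pseudo-finite dimensions, Notre Dame J. Form. Log. 54 (2013).
\bibitem{kr} N. H. Katz and K. M. Rogers, On the polynomial Wolff axioms, Geom. Funct. Anal. 28 (2018).
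\bibitem{kz} N. H. Katz and J. Zahl, A Kakeya maximal function estimate in four dimensions using planebrushes, Rev. Mat. Iberoam. 37 (2021).
\bibitem{kul} N. Kulkarni, A Kakeya estimate for sticky sets using a planebrush, arXiv:2611.41538.
\bibitem{nadel} A. M. Nadel, The boundedness of degree of Fano varieties with Picard number one, J. Amer. Math. Soc. 4 (1991).
\bibitem{oai} OpenAI, Every four-dimensional Kakeya set has full Hausdorff dimension, preprint (2026), github.com/openai/math.
\bibitem{osw} T. Orponen, P. Shmerkin and H. Wang, Kaufman and Falconer estimates for radial projections and a continuum version of Beck's theorem, Geom. Funct. Anal. 34 (2024).
\bibitem{rc1} M. Rai Choudhuri, An improved bound on the Hausdorff dimension of sticky Kakeya sets in $\RR^4$, Rev. Mat. Iberoam. 42 (2026); arXiv:2410.23579.
\bibitem{rc2} M. Rai Choudhuri, New bound on the Hausdorff dimension of Kakeya sets in $\RR^4$, arXiv:2610.12480.
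\bibitem{ry} N. Roytwarf and Y. Yomdin, Bernstein classes, Ann. Inst. Fourier 47 (1997).
\bibitem{wz1} H. Wang and J. Zahl, Sticky Kakeya sets and the sticky Kakeya conjecture, J. Amer. Math. Soc. 39 (2026); arXiv:2210.09581.
\bibitem{wz2} H. Wang and J. Zahl, Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions, arXiv:2502.17655.
\bibitem{wolff} T. Wolff, An improved bound for Kakeya type maximal functions, Rev. Mat. Iberoam. 11 (1995).
\bibitem{yc} Y. Yomdin and G. Comte, Tame geometry with application in smooth analysis, Lecture Notes in Math. 1834, Springer (2004).
\end{thebibliography}

\end{document}
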